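# The Andrews–Zagier asymptotics for arbitrary $q$-hypergeometric series

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statement of results

Consider independent trials, the $n$-th of which fails with probability $q^n$, where $q=e^{-s}$. In their work on bootstrap percolation, Holroyd, Liggett, and Romik [HLR] studied the probability $g_k(q)$ that no $k$ consecutive trials fail. The quotient $g_k(q)/(q;q)_\infty$ counts partitions without $k$ consecutive part sizes, and Andrews [An] showed that
$$g_k(q)=\sum_{a,b\ge0}\frac{(-1)^aq^{\binom{k+1}2(a+b)^2+(k+1)\binom{b+1}2}}{(q^k;q^k)_a\,(q^{k+1};q^{k+1})_b}.$$
He conjectured the leading behavior as $s\to0$, which Kane and Rhoades [KR] proved. Zagier's computations suggested the much finer formula
$$g_3(e^{-s})\sim\sqrt{\frac{2\pi}{s}}\,e^{-\frac{\pi^2}{36s}+\frac s{24}}\Big(\frac13+c_1s^{\frac13}t_1(s)+c_2s^{\frac23}t_2(s)\Big),\qquad t_1,t_2\in\mathbb Q[[s]],\tag{1.1}$$
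where $c_1$ and $c_2$ involve $\Gamma(\frac13)$ and $\Gamma(\frac23)$. Bringmann, Parry, and Rhoades [BPR] proved (1.1), and its analogue for every $k$, by a comparison with Wright's function.

In (1.1) the exponents are rational, and the infinitely many coefficients are rational multiples of three numbers. Similar behavior is known for Nahm sums with a positive definite quadratic form [Za, VZ, GZ1], and it is an ingredient in the proof of one direction of Nahm's conjecture [CGZ]. Those results rest on a nondegenerate saddle point. A general series can have massive cancellation, and its saddle points can be degenerate, non-isolated, or at infinity. Series outside the positive nondegenerate setting have been treated one family at a time, as in [BPR, FMRS].

We show that (1.1) is the general rule. Put $\mathbf e(z):=e^{2\pi iz}$ and $q^\alpha:=\mathbf e(\alpha\tau)$. A *$q$-hypergeometric series* is a finite linear combination, with coefficients in some field $\overline{\mathbb Q}(q^{1/L})$, of functions of $\tau$ of the form
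$$\sum_{n\in\mathbb N_0^d}\mathbf e(\beta\cdot n)\,q^{Q(n)}\prod_{j}\big(\xi_jq^{\ell_j(n)};q^{d_j}\big)_\infty^{\pm1}.\tag{1.2}$$
Here $j$ runs over a finite set, $\beta\in\mathbb Q^d$, $d_j\in\mathbb Q_{>0}$, and the $\xi_j$ are roots of unity. The $\ell_j$ are affine forms with nonnegative rational coefficients and $\ell_j(0)>0$. Finally, $Q$ is a rational polynomial of degree at most two with $Q(n)\gg|n|$ for large $n$.

Since $(a;q)_n=(a;q)_\infty/(aq^n;q)_\infty$, this class contains the $g_k$, all Nahm sums, Ramanujan's mock theta functions, and false theta functions. We assume no positivity of the terms, no definiteness of $Q$, and nothing about saddle points.

**Theorem 1.1.** *Let $f\neq0$ be a $q$-hypergeometric series and $r\in\mathbb Q$. As $s\to0^+$,*
$$f\Big(r+\frac{is}{2\pi}\Big)\sim\sum_{j=1}^Jc_j\,e^{V_j/s}s^{\alpha_j}(\log s)^{k_j}\,t_j(s),\qquad \alpha_j\in\mathbb Q,\quad t_j\in\mathbb Q[[s]],$$
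*with $c_j,V_j\in\mathbb C$ and $k_j\in\mathbb N_0$. The formal sum on the right is nonzero. The $V_j$ have a common real part $v$, and for every $M$ a sufficiently long truncation has error $O(e^{v/s}s^M)$.*

This follows from an exact formula. Let $\mathcal S$ denote Borel summation in a fixed direction $\theta\in(0,\frac\pi2)$, chosen outside a countable set.

**Theorem 1.2.** *For $f$ and $r$ as above there are a number field $K$, an integer $L$, numbers $V_j\in\mathbb C$, Borel summable series $T_j\in K((s^{1/L}))[\log s]$, and convergent power series $p_j$ such that, for small $s>0$,*
$$f\Big(r+\frac{is}{2\pi}\Big)=\sum_{j=1}^Je^{V_j/s}\,\mathcal ST_j(s)\,p_j\big(e^{-4\pi^2/(Ls)}\big).\tag{1.3}$$

The transcendental constants do not multiply as the root of unity varies. For $r=h/m$ in lowest terms, let $f_{r,V}$ be the formal series that multiplies $e^{V/(m^2s)}$ when the $p_j$ in (1.3) are expanded.

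**Theorem 1.3.** *For every $f$ and $V\in\mathbb C$ there is a finite-dimensional $\overline{\mathbb Q}$-subspace $\Omega_V\subset\mathbb C$ with the following property. For every $r=h/m$, the series $f_{r,V}$, written in the monomials $s^\alpha(\log m^2s)^k$, has all its coefficients in $\Omega_V$.*

**Corollary 1.4.** *The finite radial limits of a $q$-hypergeometric series, taken at all roots of unity where they exist, span a finite-dimensional vector space over $\overline{\mathbb Q}$.*

*Remark.* Theorem 1.1 is a $q$-analogue of Garoufalidis's theorem on balanced hypergeometric multisums [Ga]. Theorem 1.3 resembles Manin's theorem on the periods of a modular form. We do not compute the constants, so the explicit formulas of [BPR] remain finer information about $g_k$.

The proof has two parts. First, $f$ belongs to a system of difference equations in $1/s$ with convergent coefficients. This is an instance of the holomorphic quantum modularity discovered by Garoufalidis and Zagier [GZ2] and studied in [GW, GRW], and the use of Faddeev's quantum dilogarithm comes from those works. Second, this system is formally the flow of a differential equation over a number field. We construct that equation by quantizing a compactification of Nahm's equations, in the spirit of [KS], and we control its exponents with a theorem of Sabbah and Saito [SS].

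Section 2 collects preliminaries. Section 3 proves the transformation law, and Section 4 constructs the differential equation. Section 5 combines them.

## 2. Notation and preliminary results

For vectors we write $y^\nu:=\prod_i y_i^{\nu_i}$ and $q^\nu x:=(q^{\nu_i}x_i)_i$, and we apply scalar functions coordinatewise. The field of convergent Laurent series is $\mathbb C(\{s\})$.

A series in $\mathbb C((s^{1/L}))[\log s]$ is called summable if it is a finite sum of terms $s^\alpha(\log s)^kT(s)$, with $T$ a Borel summable power series. The map $\mathcal S$ is a ring homomorphism that fixes convergent series. It commutes with positive rescalings of $s$ and with $s\mapsto s/(1+\epsilon s)$. Moreover, $\mathcal ST\sim T$ in a sector around the positive axis.

Let $\mathcal T$ be the space of germs of the form (1.3), where the $T_j$ may have complex coefficients. Each $f\in\mathcal T$ is a convergent sum $\sum_Ve^{V/s}\mathcal S[f]_V$, with finitely many $V$ in any right half-plane. If some $[f]_V$ is nonzero, then the nonzero terms with maximal $\operatorname{Re}V$ form an asymptotic expansion of $f$. Its leading coefficient is a nonzero trigonometric polynomial in $1/s$, so $f\ne0$. Hence the formal series $[f]_V$ depends only on $f$. It is $\mathbb C(\{s\})$-linear in $f$.

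We use the following classical fact ([BF], [PS, Chapter 9]). If $B$ is holomorphic at $0$ and $B(0)$ is diagonal and invertible, then every formal power series solution of
$$Y\Big(\frac s{1+\epsilon s}\Big)=B(s)Y(s)\qquad(\epsilon\neq0)\tag{2.1}$$
is Borel summable in all but countably many directions. Only countably many systems occur below, so one direction $\theta$ serves for all of them.

**Lemma 2.1.** *Let $\epsilon=iL/2\pi$ and $B\in\mathrm{GL}_n(\mathbb C(\{s\}))$. Suppose that (2.1) has a formal fundamental matrix $Hs^Ee^{\mathsf V/s}$, where $H\in\mathrm{GL}_n(\mathbb C((s)))$ and $\mathsf V$ is diagonal and commutes with $E$. Let $J$ be a solution that is holomorphic and $O(e^{C/|s|})$ in a sector around the positive axis. Then*
$$J=\mathcal S(H)\,s^Ee^{\mathsf V/s}\,p\big(e^{-4\pi^2/(Ls)}\big),$$
*where the vector $p$ is meromorphic at $0$.*

*Proof.* After a gauge transformation by a long truncation of $H$, we may assume $H(0)=1$. Then $H$ solves $H(s/(1+\epsilon s))=BH(1+\epsilon s)^Ee^{-\epsilon\mathsf V}$, a system of the above kind, so $H$ is summable. The vector $(\mathcal S(H)s^Ee^{\mathsf V/s})^{-1}J$ is $\epsilon$-periodic in $1/s$ and grows at most exponentially. Its Fourier expansion gives $p$. ∎

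Next we pass to a standard form. Let $A$ be a symmetric integral $N\times N$ matrix, with rows $A_i$ and diagonal $a$, such that $n^TAn\ge0$ for $n\in\mathbb N_0^N$. Put
$$F(x;q):=\sum_{n\in\mathbb N_0^N}\mathsf t(n),\qquad \mathsf t(n):=\frac{(-1)^{a\cdot n}q^{\frac12(n^TAn+a\cdot n)}x^n}{(q;q)_{n_1}\cdots(q;q)_{n_N}}.$$
This series converges when all $|x_i|<1$, and it satisfies
$$F(x)-F(q^{e_i}x)=(-q)^{a_i}x_iF(q^{A_i}x).\tag{2.2}$$

**Lemma 2.2.** *The class of $q$-hypergeometric series is stable under $\tau\mapsto\tau+r$ for $r\in\mathbb Q$. After replacing $\tau$ by $\tau/D$ for some $D\in\mathbb N$, every such series is an $\overline{\mathbb Q}(q^{1/L})$-linear combination of series*
$$F(\xi q^\alpha;q),\qquad \xi=\mathbf e(\beta),\quad\alpha,\beta\in\mathbb Q^N,\tag{2.3}$$
*in which the exponent of $q$ is $\gg|n|$ for large $n$.*

*Proof.* For the first claim, split $n$ into residue classes and use $(z;p)_\infty=\prod_{i<k}(zp^i;p^k)_\infty$. The same two operations, with a rescaling of $\tau$, reduce (1.2) to the case where all $d_j=1$, the linear parts of the $\ell_j$ are integral, and $Q$ has integral Hessian. Multiply the summand by
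$$1=\prod_i\frac{(q;q)_\infty}{(q;q)_{n_i}(q^{n_i+1};q)_\infty}$$
and expand every infinite product by Euler's identities. The result is a power of $q$ times a series (2.3). The lower bound on the exponent persists because $\ell_j(0)>0$, and it implies $n^TAn\geq0$ on $\mathbb N_0^N$. ∎

Let $\mathbb T:=(\mathbb C^*)^N$. The limit $q\to1$ of (2.2) is the variety $\Lambda\subset\mathbb T\times\mathbb T$ given by Nahm's equations
$$y_i+w_i=1,\qquad w_i:=(-1)^{a_i}x_iy^{A_i}.$$
It is irreducible, since $y$ determines $x$. The projection to $x$ has a sheet on which $y\to1$ as $x\to0$, so it is generically finite. Let $\mu$ be its degree and $\Lambda^\circ$ its étale locus. Choose $\nu_1,\dots,\nu_\mu\in\mathbb Z^N$ such that the $y^{\nu_j}$ form a basis of $\mathbb Q(\Lambda)$ over $\mathbb Q(x)$. For a function $\Phi$ of $x$, write $\vec\Phi$ for the column vector $(\Phi(q^{\nu_j}x))_j$.

Let $X$ be a smooth projective toric compactification of the $y$-torus on which every map $(1:y_i:y^{A_i})$ is a morphism. Let $\mathcal L_i$ be the invertible sheaf generated by $1,y_i,y^{A_i}$. Let $\mathcal Z\subset X\times\mathbb T$ be the zero scheme of the sections $1-y_i-w_i$ of the $\mathcal L_i$. It is proper over the $x$-torus.

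Choose a toric ample sheaf $\mathcal L$ so large that none of the sheaves $\mathcal L(I):=\mathcal L\otimes\bigotimes_{i\in I}\mathcal L_i^{-1}$, for $I\subset\{1,\dots,N\}$, has higher cohomology. The sections of $\mathcal L$ are spanned by the $y^\nu$ with $\nu$ in a finite set $\Delta$. We can make $\Delta$ contain any given finite set, in particular all $\nu_j$.

**Lemma 2.3.** *The scheme $\mathcal Z$ is smooth, and $\mathcal Z\setminus\Lambda$ is a normal crossing divisor. There is a nonzero $P\in\mathbb Q[x,q]$ such that the shifts of (2.2) supported in $\Delta$ express each $P\cdot F(q^\nu x)$, $\nu\in\Delta$, as a $\mathbb Q[x,q^{\pm1}]$-combination of the entries of $\vec F$.*

*Proof.* Let $z\in\mathcal Z$. For each $i$, one of the pairs
$$(\eta_i,\rho_i)=(w_i,y_i),\quad(y_i,w_i),\quad(y_i^{-1},-y_i^{-1}w_i)\tag{2.4}$$
has $\eta_i$ regular and $\rho_i$ invertible at $z$. Up to signs, the $\eta_i$ and $\rho_i$ form a basis of the characters of $\mathbb T\times\mathbb T$. So the smallest toric chart containing $z$ is $Y\times\mathbb T$, where $Y$ is a smooth toric variety for the $\eta$-torus and $\rho$ is the coordinate on the second factor. In this chart $\mathcal Z$ is the graph $\rho=1-\eta$. This proves the first claim.

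The generic fiber of $\mathcal Z\to\mathbb T$ is therefore $\operatorname{Spec}\mathbb Q(\Lambda)$. Its Koszul resolution shows that, over $\mathbb Q(x)$,
$$H^0(\mathcal L)\Big/\sum_i(1-y_i-w_i)H^0(\mathcal L(\{i\}))\cong\mathbb Q(\Lambda).$$
Thus at $q=1$ the relations and the $y^{\nu_j}$ span $\mathbb Q(x)^\Delta$. A maximal minor that is nonzero at $q=1$ gives $P$. ∎

In particular, every $F(q^\nu x)$ is a $\mathbb Q(x,q)$-combination of the entries of $\vec F$. It follows that $F$ is meromorphic for all $x\in\mathbb T$ and $0<|q|<1$.

**Lemma 2.4.** *Let $q=\mathbf e(h/m)e^{-s}$. As $s\to0$ with $|\arg s|\le\frac\pi4$, we have, uniformly for small $x$,*
$$F(x;q)\sim\Phi_{h/m}:=e^{V(x^m)/(m^2s)}\varphi_{h/m}(x,s).$$
*Here $V=\sum_i\operatorname{Li}_2(1-y_i)+\frac12(\log y)^TA\log y$ on the sheet $y\to1$, so that $dV=-\log y\cdot d\log x$. The coefficients of the power series $\varphi_{h/m}$ in $s$ are algebraic over $\mathbb Q(x)$.*

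*For $h/m=0$ we omit the index. Then $\varphi=\psi_0(1+\sum_{k\ge1}\psi_ks^k)$, where $\psi_0^{\pm2}$ and the $\psi_k$ are regular functions on $\Lambda^\circ$ defined over $\mathbb Q$.*

*Proof.* For the formal series obtained by expanding each $x$-coefficient of $\log F$, these properties are a theorem of Garoufalidis, Scholze, Wheeler, and Zagier [GSWZ, Section 1]. They identify that series with a formal Gaussian integral. It remains to see that the expansion is asymptotic.

Put $Y_i:=F(q^{e_i}x)/F(x)$. By (2.2), $1-Y_i$ equals $(-q)^{a_i}x_i$ times a fixed product of at most $k$ factors $Y_j(q^\nu x)^{\pm1}$, for some $k$. By induction, the coefficient of $x^n$ in $1-Y_i$ is a Laurent polynomial in $q$ of degree $O(|n|^2)$. On $|q|=1$ it is majorized by the corresponding coefficient of the convergent solution of $U=(x_1+\dots+x_N)(1-U)^{-k}$. It contains no negative powers of $q$, because $F\in\mathbb Z[[q,x]]$.

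By the maximum principle and Bernstein's inequality, the $j$-th $q$-derivative of $[x^n]\log Y_i$ is thus $O_j(C^{|n|}|n|^{2j})$ on $|q|\le1$. For $n_i>0$ we have $[x^n]\log F=[x^n]\log Y_i/(q^{n_i}-1)$. In the sector, each derivative of $s/(q^{n_i}-1)$ is polynomially bounded in $n_i$. Hence $s\log F$ is smooth up to $s=0$, uniformly for small $x$. ∎

Finally, call a sheaf of $\mathbb C((s))$-vector spaces with a connection $s\partial_s$ *tame* if it is constructible and its stalks are regular singular with rational exponents. Tameness is preserved by kernels, cokernels, extensions, direct summands, and finite direct images. The following is [SS, Theorem 2], combined with the quasi-unipotence of the monodromy of vanishing cycles.

**Theorem 2.5** (Sabbah–Saito). *Let $G$ be a holomorphic function on a complex manifold. The cohomology sheaves of the de Rham complex of $\mathcal O((s))e^{G/s}$, restricted to $G^{-1}(0)$, are tame.*

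## 3. The transformation law

In this section we write $x=\mathbf e(u)$. A matrix $\gamma=\left(\begin{smallmatrix}h'&h\\m'&m\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$ acts by $\gamma(u,\tau):=(u/(m'\tau+m),\gamma\tau)$.

**Proposition 3.1.** *Let $\gamma$ have nonnegative entries, and let $R>0$. There is a matrix $U_\gamma(u,\tau)$, meromorphic in a full neighborhood of $\{|u|\le R\}\times\{0\}$, such that $\vec F\circ\gamma=U_\gamma\vec F$ there for $\operatorname{Im}\tau>0$.*

*Proof.* The matrix $\gamma$ is a product of copies of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, which fixes $\vec F$, and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. So it suffices to treat the latter, for $\tau$ near $[0,R]$.

Put $\omega:=1+\tau=b^2$, $\tilde q:=\mathbf e(\tau/\omega)$, and $\tilde x:=\mathbf e(u/\omega)$. Let $b$ range over a disc that contains $[1,\sqrt{1+R}]$ and has closure in $\operatorname{Re}b>0$. Let $u$ range over $|\operatorname{Re}(u_i/b)|<R'$, with $R'$ large. By Lemma 2.3, it is enough to write each $F(\tilde q^\nu\tilde x;\tilde q)$ as a finite combination of the $F(q^nx;q)$ with coefficients holomorphic in $(u,b)$.

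*Step 1: the ratio of the summands.* The function
$$\psi(z):=\frac{(\tilde q\,\mathbf e(z/\omega);\tilde q)_\infty}{(q\,\mathbf e(z);q)_\infty}$$
is the reciprocal of Faddeev's quantum dilogarithm at $iz/b+\frac i2(b-b^{-1})$. We recall its properties from [AK, Appendix A]. It is meromorphic for $\operatorname{Re}b>0$, with zeros $\mathbb N+\omega\mathbb N_0$ and poles $-\mathbb N_0-\omega\mathbb N$. It satisfies $\psi(z+\omega)=(1-q\mathbf e(z))\psi(z)$. It grows at most exponentially at the ends of every strip $|\operatorname{Re}(z/b)|<\varrho$.

Write $\langle\phi\rangle:=\sum_n\phi(n\tau)\mathsf t(n)$ and
$$g(z):=\mathbf e\Big(\frac{2\nu\cdot z-z^TAz-\tau a\cdot z-2u\cdot z}{2\omega}\Big)\prod_i\frac{\psi(z_i)}{\psi(0)}.$$
Comparing summands gives $F(\tilde q^\nu\tilde x;\tilde q)=\langle g\rangle$. With $y=\mathbf e(z)$, define commuting operators
$$S_i\phi(z):=\phi(z-e_i),\qquad E_i\phi(z):=\frac{1-y_i}{w_i}\,\phi(z-\omega e_i).$$
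The functional equation of $\psi$ gives $E_ig=g$. Shifting $n_i$ by one gives
$$\langle E_i\phi\rangle=\langle S_i\phi\rangle,\tag{3.1}$$
where the terms with $n_i=0$ on the left vanish because of the factor $1-y_i$. In particular, translating $g$ by a nonnegative integer vector changes neither $\langle g\rangle$ nor the equations $E_ig=g$.

After such a translation, $g$ is holomorphic and $O(e^{C|z|})$ on a tube $|\operatorname{Re}(z_i/b)|<\varrho$ of any prescribed width. Let $\mathcal H$ be the space of such functions. We require that they depend holomorphically on $(u,b)$, with $C$ uniform and the implied constant locally uniform. Each of the finitely many operations below narrows the tube by a bounded amount, and we suppress this from the notation.

*Step 2: a Koszul complex.* For a function $\phi$ of one variable, a large integer $\kappa$, and $0<\operatorname{Re}(z/b)<\operatorname{Re}(1/b)$, put
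$$k(z):=\frac1{2i}\int_{ib\mathbb R}\phi(v)\Big(\frac{\cos2\pi z}{\cos2\pi v}\Big)^\kappa\cot\pi(v-z)\,dv.$$
By the residue theorem, $k$ continues across the contour and satisfies $k(z+1)-k(z)=\phi(z)$. This equation extends $k$ to the strip with exponential growth. Thus each $S_i-1$ has a right inverse on $\mathcal H$ that acts only on $z_i$. The Koszul complex of the $S_i-1$ is therefore exact in positive degrees. Its cohomology in degree zero consists of Laurent polynomials in $y$.

Adjoin anticommuting symbols $\mathsf a_i,\mathsf b_i$ to $\mathcal H$, and put
$$d:=\sum_i(S_i-1)\mathsf a_i+\sum_i(E_i-1)\mathsf b_i.$$
The element $g\,\mathsf a_1\cdots\mathsf a_N$ is closed. Applying the exactness $N$ times shows that it is cohomologous to $p\,\mathsf b_1\cdots\mathsf b_N$. Here $p=\sum_np_n(u,b)y^n$ is a Laurent polynomial with holomorphic coefficients.

*Step 3: summation.* Suppose that $|b|=1$ and $\operatorname{Im}b>0$. Then $\tau/b$ is purely imaginary, so all points $n\tau$ lie in the tube. If the $\operatorname{Im}u_i$ are large, then $\langle\phi\rangle$ converges for every $\phi$ that occurred above.

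Define a functional in degree $N$ by substituting $\mathsf b_i=-\mathsf a_i$ and applying $\langle\cdot\rangle$ to the coefficient of $\mathsf a_1\cdots\mathsf a_N$. By (3.1) it vanishes on exact elements. Hence
$$F(\tilde q^\nu\tilde x;\tilde q)=(-1)^N\sum_np_n(u,b)F(q^nx;q).$$
Analytic continuation removes the extra conditions on $u$ and $b$. ∎

Take the $\operatorname{Im}u_i$ large, put $\tau=is/2\pi$, and let $s\to0^+$. Lemma 2.4 then gives the formal identity
$$\vec\Phi_{h/m}\circ\gamma=U_\gamma\vec\Phi,\tag{3.2}$$
where both sides are expanded in $s$ with $u$ fixed. We continue it, one coefficient at a time, along generic paths in $\mathbb T$. Any such path lifts to the $u$-space with a prescribed endpoint, and $R$ is arbitrary. Since $\Lambda$ is irreducible, (3.2) holds on all $\mu$ sheets, with the same matrix $U_\gamma$.

## 4. The differential equation

Fix $\xi=\mathbf e(\beta)$ with $\beta\in\mathbb Q^N$. Write $x=\xi e^t$ and $q=e^{-s}$, and put
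$$\delta:=s\partial_s+t\cdot\partial_t,\qquad\sigma_\epsilon(t,s):=\frac{(t,s)}{1+\epsilon s}.$$
Thus $\sigma_\epsilon$ is the flow of $-s\delta$. Let $Z$ be the fiber of $\mathcal Z$ over $t=0$, and let $Z_1,Z_2,\dots$ be its connected components. This compact set records all saddle points, including those at infinity.

**Lemma 4.1.** *There is a holomorphic function $W$ near $Z$ with $dW=t\cdot d\log y$ and $W|_Z=0$.*

*Proof.* On $\Lambda$ the form equals $d(V+t\cdot\log y)$, so it is closed. It has logarithmic poles along $\mathcal Z\setminus\Lambda$, and its residues are linear forms in $t$. Residues of a closed form are constant, so they vanish on the components that meet $Z$. The form is therefore holomorphic near $Z$. Its pullback to each stratum vanishes where $t=0$, so local primitives are locally constant on $Z$. Those that vanish on $Z$ glue. ∎

Choose disjoint connected neighborhoods of the $Z_j$ on which $W$ is defined, and a polydisc $\mathbb D\ni0$ whose preimage lies in their union. Continue $\Phi$ into each neighborhood, and then inside it to all points above a generic point of $\mathbb D$. Near $Z_j$ we then have $V+t\cdot\log y=V_j+W$ for a constant $V_j$. Put
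$$\Phi^0:=e^{-V_j/s}\Phi=e^{(W-t\cdot\log y)/s}\varphi .$$
A change of branch multiplies $\Phi^0$ by $\pm e^{2\pi in\cdot t/s}$, which is invariant under $\sigma_\epsilon$. Let $\mathbf\Phi$ and $\mathbf\Phi^0$ be the matrices whose columns are $\vec\Phi$ and $\vec\Phi^0$ on the $\mu$ sheets. They are invertible because the $y^{\nu_j}$ form a basis.

We now quantize $\mathcal Z$. On holomorphic functions on $X\times\mathbb D$ with values in $\mathbb C[[s]]$, define
$$f\star g:=\sum_{n\in\mathbb N_0^N}\frac{(-s)^{|n|}}{n!}\,(y\partial_y)^nf\cdot(x\partial_x)^ng .$$
This is composition of operators, with $y_i$ acting as $x_i\mapsto qx_i$. It makes sense on all of $X$ and respects toric line bundles. The elements $P_i:=1-y_i-q^{a_i}w_i$ commute and express (2.2). Put
$$\mathcal M:=\mathcal L[[s]]\Big/\sum_i\mathcal L(\{i\})[[s]]\star P_i .$$

The Koszul complex of the $P_i$, with terms $\mathcal L(I)[[s]]$, reduces modulo $s$ to a resolution of $\mathcal L|_{\mathcal Z}$. By successive approximation on Stein open sets, it is a resolution of $\mathcal M$. Hence $\mathcal M$ is supported on $\mathcal Z$ and has no higher cohomology on $X\times\mathbb D$. Its module of sections $M$ is generated over $\mathcal O(\mathbb D)[[s]]$ by the $y^\nu$, $\nu\in\Delta$, subject to the shifts of (2.2).

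Symbols act on expressions $\phi\,e^{G/s}$ as formal pseudodifferential operators, by Taylor expansion around the graph of $dG$. A monomial $y^\nu$ acts as the corresponding $q$-shift. On $\Lambda^\circ$, the map $f\mapsto f\Phi^0$ is an isomorphism $\mathcal M\cong\mathcal O[[s]]\Phi^0$, since it is one modulo $s$. Through it, $s\delta$ and $\sigma_\epsilon^*$ act on $\mathcal M|_{\Lambda^\circ}$, independently of the branch. The next lemma extends these actions over the degenerate points and the points at infinity.

**Lemma 4.2.** *The operators $s\delta$ and $\sigma_\epsilon^*$ extend to $\mathcal M$ near every $z\in Z$. There are coordinates $(\lambda,v,\zeta)$ on $\mathcal Z$ centered at $z$ and an isomorphism $\mathcal M\cong\mathcal O[[s]]\zeta^ne^{G/s}$, with $n$ integral and $G(z)=0$, such that, after a rational linear change of $t$,*
$$t=(\lambda,\ s\partial_v,\ s\zeta\partial_\zeta)+s\kappa,\qquad\delta=s\partial_s+\lambda\cdot\partial_\lambda-\frac d2+\frac{R(t,s)}s.\tag{4.1}$$
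*Here $\kappa\in\mathbb Q^N$, $d\in\mathbb N_0$, and $R\in\mathbb C[t][[s]]$ vanishes to second order at the origin.*

*Proof.* Choose the pairs (2.4), formed with the product $\star$ and with $q^{a_i}w_i$ in place of $w_i$. Then $\rho_i\star\eta_i=q^{\varepsilon_i}\eta_i\star\rho_i$ with $\varepsilon_i=\pm1$, and elements with different indices commute. Each $P_i$ is a left monomial multiple of $1-\eta_i-\rho_i$.

Reordering symbols so that $\eta$ stands to the left of $\rho$ amounts to applying $e^{sD}$, where $D$ is a rational quadratic polynomial in invariant vector fields. This preserves toric line bundles. So symbols act on functions on $Y$, with $\rho_i$ acting as $\eta_i\mapsto q^{\varepsilon_i}\eta_i$. The series
$$\Psi:=\exp\sum_i\sum_{k\ge0}\frac{B_k(1)}{k!}(\varepsilon_is)^{k-1}\operatorname{Li}_{2-k}(\eta_i),$$
where the $B_k$ are the Bernoulli polynomials, is annihilated by every $P_i$. Its exponent is holomorphic at $z$, since $\eta_i(z)\ne1$; we use the principal branch when $\eta_i(z)=0$. The map $f\mapsto f\Psi$ identifies $\mathcal M$ with $\mathcal L|_{\mathcal Z}[[s]]\Psi$, as one checks modulo $s$.

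Write $Y$ as the product of an affine space, with coordinates $\zeta$ vanishing at $z$, and a torus, on which we use logarithmic coordinates. Since $x_i$ and $\rho$ are invertible at $z$, the operator $x_i$ is a character of this torus times a $q$-shift and a scalar. Hence $t_i$ acts as
$$s\cdot(\text{invariant vector field})+(\text{affine function of the logarithmic coordinates})+s\kappa_i,$$
with rational linear part and $\kappa_i\in\mathbb Q$.

The $t_i$ commute and are independent. Their linear parts therefore span a Lagrangian subspace of the symplectic space spanned by the $s\eta_i\partial_{\eta_i}$ and $\log\eta_i$. This subspace contains every $s\zeta_l\partial_{\zeta_l}$, because these operators commute with all $t_i$. We obtain the first formula in (4.1) by making rational linear changes of $t$ and of the logarithmic coordinates, and by conjugating with $e^{Q_0(\lambda,v)/s}$ for a quadratic polynomial $Q_0$. No constants remain in the $\lambda$- and $\zeta$-components, since $t(z)=0$. The constant term of $Q_0$ is chosen so that $G(z)=0$.

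Now work at a nearby point of $\Lambda^\circ$. Put $t':=t-s\kappa$, and define by formal stationary phase
$$I(g):=\int g(t'_\lambda,v,\zeta)\exp\Big(-\frac{t'_v\cdot v+t'_\zeta\cdot\log\zeta}{s}\Big)\,dv\,\frac{d\zeta}\zeta .$$
The critical point is nondegenerate because the projection is étale. Let $d$ be the number of integration variables. The map $I$ commutes with $t$, and it carries $(-s\partial_\lambda,v,\log\zeta)$ to $-s\partial_t$.

The operators $\log y$, taken in the basis dual to $t$, have the same commutators with $t$ as $(-s\partial_\lambda,v,\log\zeta)$. The difference is thus an affine function of $t$ and $s$. Since the $\log y_i$ commute, it has the form $\partial_tQ_1$, with $Q_1(t,s)$ of degree at most two. Therefore $e^{-Q_1/s}I$ commutes with $t$ and with all $q$-shifts, as does $f\mapsto f\Phi^0$. The ratio of these two maps is invariant under the shifts. After adding an affine function of $t$ to $Q_1$, it follows that the isomorphism onto $\mathcal O[[s]]\Phi^0$ is
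$$g\longmapsto s^{-d/2}C_0(s)\,e^{-Q_1/s}I(g),\qquad C_0\in\mathbb C[[s]]^\times.\tag{4.2}$$

The map $I$ carries $s\partial_s+\lambda\cdot\partial_\lambda$ to $\delta$. Since $\delta(t_i/s)=0$, formula (4.2) gives the second formula in (4.1), up to a term $-Q_1(0,0)/s$. Modulo $s$, the operator $s\delta$ is multiplication by $-W$. Evaluating at $z$, where $W=G=0$, shows that $Q_1(0,0)=0$.

Likewise, $\sigma_\epsilon^*$ corresponds to the substitution $(\lambda,s)\mapsto(\lambda,s)/(1+\epsilon s)$, followed by multiplication by a unit depending on $t$ and $s$. Both formulas define operators on $\mathcal M$ near $z$. The local extensions glue, because they agree on the dense set $\Lambda^\circ$. ∎

Shrink $\mathbb D$ accordingly. Let $1_j$ be the diagonal matrix that selects the sheets near $Z_j$. Define matrices $C,\Gamma_\epsilon,\Pi_j$ by
$$\delta\mathbf\Phi^0=C\mathbf\Phi^0,\qquad\mathbf\Phi^0\circ\sigma_\epsilon=\Gamma_\epsilon\mathbf\Phi^0,\qquad\mathbf\Phi^01_j=\Pi_j\mathbf\Phi^0.$$
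The $\Pi_j$ are complementary idempotents that commute with $\delta-C$. Moreover,
$$\partial_\epsilon\Gamma_\epsilon=-\big((sC)\circ\sigma_\epsilon\big)\Gamma_\epsilon,\qquad\mathbf\Phi\circ\sigma_\epsilon=\Gamma_\epsilon\sum_je^{\epsilon V_j}\Pi_j\,\mathbf\Phi.\tag{4.3}$$

**Proposition 4.3.**

(i) *The matrices $sPC$, $P\Gamma_\epsilon$, and $P\Pi_j$ have entries in $\mathcal O(\mathbb D)[[s]]$. The coefficients of $P\Gamma_\epsilon$ are entire in $\epsilon$.*

(ii) *There is a number field $K$ such that $sPC$ and the $P\Pi_j$ have entries in $K[[t,s]]$.*

(iii) *If $\alpha\in\mathbb Q^N$ and $P(\xi q^\alpha,q)\not\equiv0$, then the system $sY'=C(-s\alpha,s)Y$ is regular singular with rational exponents.*

*Proof.* (i) By Lemma 2.3, $PM$ lies in the span of the $y^{\nu_j}$. These are independent because $\mathbf\Phi^0$ is invertible. The operators $s\delta$ and $\sigma_\epsilon^*$ preserve $M$ by Lemma 4.2, and so does the projection to the neighborhood of each $Z_j$. The local formula for $\sigma_\epsilon^*$ is holomorphic in $\epsilon$.

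(ii) Write $\mathbf\Phi^0=\mathbf R\operatorname{diag}(\Phi^0)$. By Lemma 2.4, the columns of $\mathbf R$ are the values, on the $\mu$ sheets, of one vector over $\mathbb Q(\Lambda)[[s]]$. We have $\Pi_j=\mathbf R1_j\mathbf R^{-1}$ and
$$C=(\delta\mathbf R)\mathbf R^{-1}+\mathbf R\operatorname{diag}(-W/s+\delta\log\varphi)\mathbf R^{-1}.$$
Let $K\supset\mathbb Q(\xi)$ be a number field over which all $Z_j$ are defined. Restrict to a general rational line through $t=0$. The sheets become Puiseux series over $\overline{\mathbb Q}$. The group $\operatorname{Gal}(\overline{\mathbb Q}/K)$ permutes them and preserves the component $Z_j$ in which each one ends.

By Lemma 4.1, $W$ is the termwise integral $\int_0t\cdot d\log y$, so its values are permuted in the same way. Hence each $s$-coefficient of $sPC$ and $P\Pi_j$ restricts to a series over $K$. The lines are Zariski dense, which proves (ii).

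(iii) Let $\mathcal K$ be the Koszul complex of the operators $t_i/s+\alpha_i$ on $\mathcal M[1/s]$. These commute with $\delta$. The cohomology of $\mathcal K$ is supported on the compact set $Z$, so inverting $s$ commutes with taking hypercohomology. Since $\mathcal M$ has no higher cohomology, the top hypercohomology is $(M/(t+s\alpha)M)[1/s]$. This space has the basis $y^{\nu_j}$, and its connection is given by $C(-s\alpha,s)$.

It suffices to show that the cohomology sheaves of $\mathcal K$ are tame. Indeed, a triangulation of $Z$ then builds the hypercohomology from finitely many stalks by subquotients and extensions.

We use (4.1). The $\lambda$-components form a regular sequence and simply specialize $\lambda$. What remains is the logarithmic de Rham complex $\mathcal K(n)$ of
$$\mathcal O((s))\,\zeta^ne^{G(0,v,\zeta)/s}$$
in the variables $(v,\zeta)$, now with rational $n$. On cohomology $t$ acts as $-s\alpha$, so $\delta$ acts as $s\partial_s-d/2$ plus a scalar in $s\mathbb C[[s]]$. These scalars do not affect tameness. Reducing the formula for $s\delta$ modulo $s$ also shows that $G$ vanishes on $Z$.

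After a substitution $\zeta_l=\tilde\zeta_l^L$, the complex $\mathcal K(n)$ is a direct summand of the direct image of a complex of the same type with integral $n$. So we may assume that $n$ is integral. On the quotient $\mathcal K(n)/\mathcal K(n+e_l)$, the operator $\zeta_l\partial_{\zeta_l}$ is the scalar $n_l$. This quotient is therefore acyclic if $n_l\ne0$. Otherwise it is a sum of two shifted complexes of the same type on $\{\zeta_l=0\}$. By induction on the dimension, we may assume that $n=0$.

The weight filtration of the logarithmic complex $\mathcal K(0)$ has as graded pieces the ordinary de Rham complexes of $\mathcal O((s))e^{G/s}$ on the closed strata. Theorem 2.5 applies to these. ∎

## 5. Proofs of the theorems

We first write $\gamma$ in the coordinates $u=\beta+t/2\pi i$ and $\tau=is/2\pi$. A direct calculation gives
$$\gamma=\iota\circ\sigma_\epsilon,\qquad\epsilon=\frac{im'}{2\pi m},\tag{5.1}$$
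where $\iota(t,s)$ is the point with
$$x=\mathbf e\Big(\frac\beta m\Big)\exp\Big(\frac tm+\frac{m'\beta}{m^2}s\Big),\qquad\tau=\frac hm+\frac{is}{2\pi m^2}.$$
Along $\iota$, the Taylor coefficients of $x$ and $q$ are algebraic. Thus the transcendental part of $\gamma$ is the flow $\sigma_\epsilon$.

*Proof of Theorem 1.2.* By Lemma 2.2 we may assume that $r=0$ and that $f$ is the series (2.3). Rescaling $s$ by $D$ only enlarges $K$ and introduces powers of $\log D$, which we absorb into the $p_j$.

Choose $L$ with $L\alpha,L\beta\in\mathbb Z^N$, and take $\gamma=\left(\begin{smallmatrix}1&0\\L&1\end{smallmatrix}\right)$. Then $\epsilon=iL/2\pi$, and $\iota$ is the integral shift $x\mapsto q^{-L\beta}x$. By Lemma 2.3, Proposition 3.1, and (3.2), there is a matrix $B(t,s)$, meromorphic at the origin, with $\vec F\circ\sigma_\epsilon=B\vec F$ and $\mathbf\Phi\circ\sigma_\epsilon=B\mathbf\Phi$. Comparing with (4.3) gives
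$$B=\Gamma_\epsilon\sum_je^{\epsilon V_j}\Pi_j.\tag{5.2}$$

Choose $\alpha^*\in\alpha+\mathbb Z^N$ with large positive entries, such that neither $P$ nor the denominators of $B^{\pm1}$ vanish identically on the line $t=-s\alpha^*$. This excludes only a proper Zariski closed set. Substitute $t=-s(\alpha^*+c)$, so that $x=\xi q^{\alpha^*+c}$. Then $\sigma_\epsilon$ fixes $c$, and $\delta=s\partial_s$. All our matrices now have entries in $\mathbb C((s))[[c]]$.

Let $J(s)$ be the vector of Taylor coefficients of $\vec F$ in $c$, up to any fixed order. Bounding the series termwise shows that $J=O(e^{C'/|s|})$ for $|\arg s|\le\frac\pi4$. The vector $J$ satisfies (2.1), with the convergent matrix induced by $B$.

The differential system induced by $C$ is an iterated extension of the one in Proposition 4.3(iii). So it is regular singular with rational exponents. It is defined over $K$, and it is split by the $\Pi_j$. Hence it has a fundamental matrix $Y=Hs^E$, where $H$ is invertible over $K((s))$ and $E$ is a rational Jordan matrix. We may arrange that the columns of each Jordan block lie in the image of a single $\Pi_j$.

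By (4.3), the matrix $(Y\circ\sigma_{\epsilon'})^{-1}\Gamma_{\epsilon'}$ is independent of $\epsilon'$. Therefore
$$Y\circ\sigma_{\epsilon'}=\Gamma_{\epsilon'}Y\qquad\text{for all }\epsilon'\in\mathbb C.\tag{5.3}$$
Let $\mathsf V$ be diagonal, with entry $V_j$ on the columns that belong to $\Pi_j$. By (5.2) and (5.3), $Ye^{\mathsf V/s}$ is a formal fundamental matrix of the difference system. Lemma 2.1 now shows that every entry of $J$ has the form (1.3).

Finally, $F(\xi q^{\alpha+c})$ is holomorphic at $c=0$. By Lemma 2.3 it is a $\mathbb Q(x,q)$-combination of the entries of $\vec F(\xi q^{\alpha^*+c})$. Clear denominators and compare the coefficients of a lowest monomial in $c$. This writes $f$ as a combination of the entries of $J$, for a large enough order, with coefficients in $K((s))\cap\mathbb C(\{s\})$. ∎

*Proof of Theorem 1.1.* Apply Theorem 1.2. Since $f\ne0$, some $[f]_V$ is nonzero. As noted in Section 2, the nonzero terms with maximal $\operatorname{Re}V$ give the asymptotic expansion. Each such $[f]_V$ is a complex linear combination of the $T_j$. Expand their coefficients in a basis of $K$ over $\mathbb Q$, and sort the exponents modulo $\mathbb Z$. ∎

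*Proof of Theorem 1.3.* It suffices to treat the series (2.3). Indeed, the rational coefficients in Lemma 2.2 have algebraic expansions at every root of unity. Moreover, passing from $\tau$ to $D\tau$ multiplies $m^2s$ by $D/\gcd(m,D)^2$, which takes only finitely many values.

By periodicity we may assume $h/m>0$. Complete it to a matrix $\gamma$ with nonnegative entries. This matrix maps the line $u=\alpha'\tau+\beta'$ to the line $u=\alpha\tau+\beta$, where
$$\alpha'=h'\alpha+m'\beta,\qquad\beta'=h\alpha+m\beta.$$
Modulo $\mathbb Z^{2N}$ there are only finitely many pairs $(\alpha',\beta')$. For each class we fix, once and for all, the data $\alpha^*,V_j,\Gamma_\epsilon,\Pi_j$ from the proof of Theorem 1.2.

Let $[\vec F]_V$ be obtained by applying $[\cdot]_V$ to each Taylor coefficient in $c$. That proof shows that $[\vec F]_V$ satisfies (5.3). It also shows that $\Pi_j[\vec F]_V=0$ unless $V-V_j\in\frac{4\pi^2}L\mathbb Z$.

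Use (5.1) with $\beta'$ in place of $\beta$, and put
$$U^0:=(U_\gamma\circ\sigma_{-\epsilon})\,\Gamma_{-\epsilon}\sum_je^{-\epsilon V_j}\Pi_j .$$
Its entries lie in the fraction field of $\mathbb C[[t,s]]$. By (3.2) and (4.3), we have $\vec\Phi_{h/m}\circ\iota=U^0\vec\Phi$ on every sheet. By Lemma 2.4, each of these two vectors is $e^{V(x)/s}$ times a series in $s$ whose coefficients are algebraic over $\mathbb Q(x)$. Hence the $s$-coefficients of $U^0$ are algebraic over $\mathbb Q(x)$ as well.

These coefficients therefore have finite orbits under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$, acting on Taylor coefficients in $t$. A complex number with a finite orbit is fixed, so $U^0$ is fixed. Consequently, after the substitution $t=-s(\alpha^*+c)$, the entries of $U^0$ lie in the field
$$\mathbb K:=\overline{\mathbb Q}((s))((c_1))\cdots((c_N)).$$

For a suitable $\nu\in\mathbb Z^N$, the function $\mathsf f:=F(q^\nu x)\circ\iota$ is holomorphic at $c=0$, where it takes the value $f(\frac hm+\frac{is}{2\pi m^2})$. Lemma 2.3 and Proposition 3.1 give
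$$\mathsf f=\mathsf r\,(U_\gamma\circ\sigma_{-\epsilon})(\vec F\circ\sigma_{-\epsilon}),$$
where $\mathsf r$ is a meromorphic row vector with entries in $\mathbb K$. Expanding in $c$ shows that the Taylor coefficients of $\mathsf f$ lie in $\mathcal T$. Applying $[\cdot]_V$ and (5.3), we obtain
$$[\mathsf f]_V=\mathsf r\,U^0\sum_je^{\epsilon(V_j-V)}\Pi_j[\vec F]_V .$$
In every nonzero term, $e^{\epsilon(V_j-V)}$ is a root of unity. Thus $[\mathsf f]_V$ lies in the $\mathbb K$-span $\mathcal E$ of the $\mu$ entries of $[\vec F]_V$. This space depends on $h/m$ only through the class of $(\alpha',\beta')$.

The series $f_{h/m,V}(s/m^2)$ is the constant term of the power series $[\mathsf f]_V$ in $c$. So it is either zero or the lexicographically leading coefficient of an element of $\mathcal E$. Elements whose leading coefficients are independent over $\overline{\mathbb Q}((s))$ are independent over $\mathbb K$. Hence all these leading coefficients span a space of dimension at most $\mu$ over $\overline{\mathbb Q}((s))$.

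Each member of a basis of that space is a finite $\overline{\mathbb Q}((s))$-combination of Taylor coefficients of $[\vec F]_V$. By the proof of Theorem 1.2, its coefficients span a finite-dimensional $\overline{\mathbb Q}$-space. We take $\Omega_V$ to be the sum of these spaces over the finitely many classes. ∎

*Proof of Corollary 1.4.* Suppose that the radial limit at $r$ exists and is nonzero. A nonconstant trigonometric polynomial in $1/s$ has no limit as $s\to0$. Theorem 1.1 therefore shows that $v=0$ and that the limit is the constant term of $f_{r,0}$. This number lies in $\Omega_0$. ∎

## References

[AK] J. E. Andersen and R. Kashaev, *A TQFT from quantum Teichmüller theory*, Comm. Math. Phys. 330 (2014).

[An] G. E. Andrews, *Partitions with short sequences and mock theta functions*, Proc. Nat. Acad. Sci. 102 (2005), 4666–4671.

[BF] B. L. J. Braaksma and B. F. Faber, *Multisummability for some classes of difference equations*, Ann. Inst. Fourier 46 (1996), 183–217.

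[BPR] K. Bringmann, D. Parry, and R. Rhoades, *On the Andrews–Zagier asymptotics for partitions without sequences*, arXiv preprint (2015).

[CGZ] F. Calegari, S. Garoufalidis, and D. Zagier, *Bloch groups, algebraic K-theory, units, and Nahm's conjecture*, Ann. Sci. Éc. Norm. Supér. 56 (2023).

[FMRS] A. Folsom, J. Males, L. Rolen, and M. Storzer, *Oscillating asymptotics and conjectures of Andrews*, arXiv:2305.16654.

[Ga] S. Garoufalidis, *G-functions and multisum versus holonomic sequences*, Adv. Math. 220 (2009).

[GRW] S. Garoufalidis, D. Radchenko, and C. Wheeler, *Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles*, arXiv:2611.12257.

[GSWZ] S. Garoufalidis, P. Scholze, C. Wheeler, and D. Zagier, *The Habiro ring of a number field*, arXiv:2412.04241.

[GW] S. Garoufalidis and C. Wheeler, *Modular q-holonomic modules*, arXiv:2203.17029.

[GZ1] S. Garoufalidis and D. Zagier, *Asymptotics of Nahm sums at roots of unity*, arXiv:1812.07690.

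[GZ2] S. Garoufalidis and D. Zagier, *Knots and their related q-series*, arXiv:2304.09377.

[HLR] A. E. Holroyd, T. M. Liggett, and D. Romik, *Integrals, partitions, and cellular automata*, Trans. Amer. Math. Soc. 356 (2004), 3349–3368.

[KR] D. M. Kane and R. C. Rhoades, *A proof of Andrews' conjecture on partitions with no short sequences*, arXiv:1204.4738.

[KS] M. Kashiwara and P. Schapira, *Deformation quantization modules*, Astérisque 345 (2012).

[PS] M. van der Put and M. F. Singer, *Galois theory of difference equations*, Lecture Notes in Math. 1666, Springer (1997).

[SS] C. Sabbah and M. Saito, *Kontsevich's conjecture on an algebraic formula for vanishing cycles of local systems*, Algebr. Geom. 1 (2014), arXiv:1212.0436.

[VZ] M. Vlasenko and S. Zwegers, *Nahm's conjecture: asymptotic computations and counterexamples*, Commun. Number Theory Phys. 5 (2011).

[Za] D. Zagier, *The dilogarithm function*, in Frontiers in Number Theory, Physics, and Geometry II, Springer (2007), 3–65.
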